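\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}

\begin{document}

\title{The high energy spectrum of the perturbed Landau Hamiltonian determines a generic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The inverse spectral problem is studied for the Landau Hamiltonian with a fixed magnetic field and a smooth compactly supported electric potential. It is shown that a generic potential, in the sense of Baire, is determined up to a Euclidean isometry by the eigenvalues lying above any given energy. Uniqueness holds among all smooth compactly supported potentials, with no assumption of symmetry, analyticity, smallness or sign. The proof rests on computing the response of the eigenvalue moments of the high clusters to a small rapidly oscillating perturbation.
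\end{abstract}

\section{Introduction and Main Results}

\textbf{1. Introduction.}
Fix $B>0$ and let
$$
H=(-i\nabla-A)^2,\qquad A(x)=\tfrac B2(-x_2,x_1),
$$
be the Landau Hamiltonian in $L^2(\R^2)$. Its spectrum is the set of infinitely degenerate eigenvalues $\Lambda_n=B(2n+1)$, $n\in\Z_+$. A real potential $V\in C_0^\infty(\R^2)$ does not change the essential spectrum \cite{AHS}, and the discrete eigenvalues of $H+V$ form clusters around the points $\Lambda_n$.

Much is known about the direct problem. For potentials of constant sign, the accumulation of eigenvalues in a fixed cluster was described in \cite{RW,MR,FP}. Korotyaev and Pushnitski \cite{KP} studied the limit $n\to\infty$. They proved that the eigenvalue moments of the $n$'th cluster have complete asymptotic expansions, and found a trace formula. Pushnitski, Raikov and Villegas-Blas \cite{PRV} identified the limiting density of eigenvalues in a cluster with the distribution of values of the X-ray transform of $V$. These results show that certain integrals built from $V$ can be read from the spectrum. Here we ask whether $V$ itself can be read from it.

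In \cite{HPUV}, inverse results for the Landau Hamiltonian are obtained from the spectra for all values of $B$. For other operators with clustering spectrum, the usual tool is the band invariants that go back to \cite{We}. With their help, Guillemin, Uribe and Wang \cite{GUW} recovered a generic analytic perturbation of the planar oscillator, even in each variable, from the semiclassical spectrum. A recent semiclassical result with a single symmetry is \cite{Wei}. For a magnetic Schr\"odinger operator on a torus, uniqueness is known for even potentials under additional hypotheses \cite{Gu,ER}. Further references can be found in \cite{DH}. We know of no earlier uniqueness theorem for the Landau Hamiltonian that uses one value of $B$ and applies to potentials without symmetry.

\textbf{2. Isospectrality and eigenvalue moments.}
A dilation reduces everything to the case $B=1$, which we assume from now on. All potentials are real. We write $W\sim_E V$ if
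$$
\dim\Ker(H+W-\lambda)=\dim\Ker(H+V-\lambda)\quad\text{for all }\lambda>E,\quad\lambda\notin\{\Lambda_n\}.
$$
If $g$ is an isometry of the plane, then $H+V\circ g$ and $H+V$ have the same eigenvalues. Indeed, they are intertwined by a product of a magnetic translation, a rotation and, possibly, a reflection composed with complex conjugation. For $r\in\N$ put
$$
K_r=\{W\in C_0^\infty(\R^2):\ \supp W\subset\{\abs x\leq r\},\ \norm W_{H^2}\leq r\}.
$$

Let $P_n$ be the projection onto $\Ker(H-\Lambda_n)$, let $R(z)=(H-z)^{-1}$, and let $\Xi_W$ be the spectral shift function of the pair $H+W$, $H$. Put $\Delta_n=[\Lambda_n-1,\Lambda_n+1)$. The moments of the $n$'th cluster are
$$
M_n^{(p)}(W)=\sum_{\lambda\in\Delta_n}(\lambda-\Lambda_n)^p,\qquad p\geq2,
$$
where the sum is over the eigenvalues of $H+W$, with multiplicities. (They are denoted by $\mu_n^{(p-1)}$ in \cite{KP}.) For $j\geq p$ define
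$$
I_n^{(j,p)}(\psi_1,\dots,\psi_j)=\frac{(-1)^j}{2\pi i}\oint_{\abs{z-\Lambda_n}=1}
\Tr\bigl(\psi_1R(z)\cdots\psi_jR(z)\bigr)(z-\Lambda_n)^{p-1}dz .
$$
For $j=p$ this equals $\Tr(\psi_1P_n\cdots\psi_pP_n)$. We use the following results of \cite{KP}, numbered as in the arXiv version. In them, $W\in K_r$ and $n_0$ depends only on $r$.

\begin{itemize}
\item[(K1)] For $n\geq n_0$, the restriction of $\Xi_W$ to $\Delta_n$ is determined by the eigenvalues of $H+W$ in $\Delta_n\setminus\{\Lambda_n\}$ (Proposition 1.1 and (1.6), (1.7)).
\item[(K2)] If $\mathbf 1$ is the indicator of a disc, then $\norm{\mathbf 1P_n\mathbf 1}\leq C(1+n)^{-1/2}$ (Lemma 3.1).
\item[(K3)] For $n\geq n_0$, $M_n^{(p)}(W)=\sum_{j\geq p}\frac pjI_n^{(j,p)}(W,\dots,W)$ (formula (4.6)).
\item[(K4)] As $n\to\infty$, each $I_n^{(j,p)}(W,\dots,W)$ tends to zero and has a complete asymptotic expansion in powers of $n^{-1/2}$ (Lemmas 4.1 and 4.2).
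\item[(K5)] $n^{1/2}M_n^{(2)}(W)\to c\iint W(x)W(y)\abs{x-y}^{-1}dx\,dy$ with an absolute constant $c>0$ (formula (4.9)).
\end{itemize}

\textbf{3. Main result.}
Let $\Omega\subset\R^2$ be a non-empty bounded open set. Denote by $X$ the Fr\'echet space of all real $V\in C^\infty(\R^2)$ with $\supp V\subset\overline\Omega$.

\begin{theorem}\label{main}
There is a dense $G_\delta$ set $\mathcal R\subset X$ with the following property. If $V\in\mathcal R$, $W\in C_0^\infty(\R^2)$ and $W\sim_EV$ for some $E\in\R$, then $W=V\circ g$ for an isometry $g$ of $\R^2$.
\end{theorem}

The proof needs an a priori estimate, which is valid for all potentials. It says that the spectrum controls the size of a potential at each frequency. Put
$$
e_N(\tau,\rho)=\frac{\rho^{2N}}{(1+\tau\rho^2)^{N+1}},\qquad
\mathcal E_N(W,\tau)=\int_{\R^2}e_N(\tau,\jap\xi)\abs{\wh W(\xi)}^2d\xi .
$$

\begin{proposition}\label{apriori}
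For all $r,N\in\N$ there is $C$ such that if $V,W\in K_r$ and $W\sim_rV$, then
$$
\mathcal E_N(W,\tau)\leq C\bigl(1+\mathcal E_N(V,\tau)\bigr),\qquad0<\tau\leq1 .
$$
In particular (let $\tau\to0$), $\norm W_{H^N}\leq C'(1+\norm V_{H^N})$.
\end{proposition}

\textbf{Remarks.}
(1) In Theorem~\ref{main}, $W$ need not be generic, close to $V$, or supported in $\overline\Omega$. Any finite number of clusters may be omitted from the data.
(2) In dimension one the picture is different: the isospectral sets of perturbations of the harmonic oscillator are infinite-dimensional \cite{CKK}.
(3) The set $\mathcal R$ comes from Baire's theorem and is not explicit. We do not decide whether all potentials, or all radial potentials, are spectrally determined.
(4) The use of heat traces to control Sobolev norms is due to Br\"uning \cite{Br}, and was sharpened by Smith and Zworski \cite{SZ}. Proposition~\ref{apriori} is a frequency-localized magnetic version of their estimates.

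\textbf{4. The structure of the paper.}
The idea is to add to a given potential a tiny wave packet of high frequency $\ka$, located at a point $x_0$. At energies of order $\ka^2$, the packet scatters a particle from one line through $x_0$ to another, and the angle between the two lines depends on the energy. The resulting change in the moments records the X-ray transform of the potential on the pencil of lines through $x_0$. Proposition~\ref{apriori} forces any isospectral potential to contain a small part of the same frequency. Hence the same pencil of values occurs in its X-ray transform. For a generic potential this happens for all $x_0$, and geometry does the rest.

The analytic part of this argument is Proposition~\ref{key}. In section~\ref{s2} we derive Theorem~\ref{main} from Propositions~\ref{apriori} and~\ref{key}. These two propositions are proved in sections~\ref{s3} and~\ref{s4}. The second proof depends on a semiclassical computation, which is done in section~\ref{s5}.

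\textbf{5. Notation.}
We write $D=-i\nabla$, $\jap\xi=(1+\abs\xi^2)^{1/2}$, $\wh f(\xi)=\int e^{-ix\cdot\xi}f(x)dx$ and $k_n=\Lambda_n^{1/2}$. The symbol $\norm\cdot$ stands for the $L^2$ norm or the operator norm, and $\norm\cdot_{S_2}$ for the Hilbert--Schmidt norm. The relation $a\lesssim b$ means $a\leq Cb$ with $C$ independent of the asymptotic parameters. We denote by $\Op_h(a)$ the Weyl quantization of $a(x,hD)$. A bounded sequence $f_h\in L^2$ has the \emph{semiclassical measure} $\nu$ if $(\Op_h(a)f_h,f_h)\to\int a\,d\nu$ for all $a\in C_0^\infty(\R^4)$. Every bounded sequence has a subsequence with such a measure; see \cite{Zw} for this and for the symbolic calculus.

\section{Proof of Theorem~\ref{main}}\label{s2}

\textbf{1. Wave packets.}
Let $\omega(\theta)=(\cos\theta,\sin\theta)$ and $\omega^\perp(\theta)=(-\sin\theta,\cos\theta)$. For $z=(x,\theta)$, let $\ell(z)$ be the line through $x$ with direction $\omega(\theta)$. The X-ray transform
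$$
u_V(x,\theta)=\int_\R V(x+s\omega(\theta))\,ds
$$
depends only on this line. For $\zeta\neq0$, let $\theta(\zeta)\in\R/\pi\Z$ be the direction orthogonal to $\zeta$. Put $\Sigma_r=\{(x,\zeta):\abs x\leq r,\ \abs\zeta=1\}$ and $S_m(a,b)=\sum_{i=0}^ma^ib^{m-i}$. For a finite measure $\nu$ on $\R^2\times\mathbb S^1$ define
$$
\Phi_m(W,\nu;\alpha)=\int S_m\bigl(u_W(x,\theta(\zeta)+\alpha),\,u_W(x,\theta(\zeta)-\alpha)\bigr)\,d\nu(x,\zeta).
$$

For $z=(x_0,\theta_0)\in\Omega\times\R$ consider the wave packet
$$
G_{z,\ka}(x)=(2\ka/\pi)^{1/2}e^{-\ka\abs{x-x_0}^2/2}\cos\bigl(\ka\,\omega^\perp(\theta_0)\cdot(x-x_0)\bigr).
$$
As $\ka\to\infty$, its norm tends to $1$. Its semiclassical measure, with $h=1/\ka$, is the measure $\nu_z$ that gives mass $1/2$ to each of the points $(x_0,\pm\omega^\perp(\theta_0))$. Let $\Pi_\ka$ be the Fourier multiplier by the indicator of $\{\abs\xi>\sqrt\ka\}$.

\begin{proposition}\label{key}
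Let $V_0\in X$, $z=(x_0,\theta_0)\in\Omega\times\R$, and let $r\geq1$, $s\geq3$ be integers. Let $\chi_0\in C_0^\infty(\Omega)$ be real and equal to $1$ near $x_0$, and put
$$
V_\ka=V_0+\ka^{-s}\chi_0G_{z,\ka}.
$$
Suppose that for a sequence $\ka\to\infty$ we are given $W_\ka\in K_r$ with $W_\ka\sim_rV_\ka$. Put $f_\ka=\ka^s\Pi_\ka W_\ka$. Then, along a subsequence, $W_\ka$ converges uniformly to some $W\in K_r$, $\norm{f_\ka}\to1$, and $f_\ka$ has a semiclassical measure $\nu$. This is a probability measure on $\Sigma_r$, and
$$
\Phi_m(W,\nu;\alpha)=\Phi_m(V_0,\nu_z;\alpha)\qquad\text{for all }m\in\Z_+,\ \alpha\in\R.
$$
\end{proposition}

\textbf{2. The set $\mathcal R$.}
Fix a dense sequence $\{a_l\}$ in $C_0^\infty(\R^4)$. For $z\in\Omega\times\R$ and $r,i\in\N$, let $\mathcal U(z,r,i)$ be the set of $V\in X$ for which there exist $\ka>i$ and $\e\geq e^{-\sqrt\ka}$ with the following two properties.

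(a) $\abs{\e^{-1}(V,G_{z,\ka})-1}<1/i$.

(b) For every $W\in K_r$ with $W\sim_rV$, the function $f=\e^{-1}\Pi_\ka W$ satisfies $\abs{\norm f-1}<1/i$, and there is a probability measure $\nu$ on $\Sigma_r$ such that for all $l,m\leq i$
$$
\Bigl|(\Op_{1/\ka}(a_l)f,f)-\int a_l\,d\nu\Bigr|<\frac1i,\qquad
\sup_\alpha\abs{\Phi_m(W,\nu;\alpha)-\Phi_m(V,\nu_z;\alpha)}<\frac1i .
$$

\begin{lemma}\label{baire}
The set $\mathcal U(z,r,i)$ is open and dense in $X$.
\end{lemma}
\begin{proof}
Let $V$ satisfy (a), (b) with some $\ka,\e$. Suppose that $V_j\to V$ in $X$ and $V_j\notin\mathcal U(z,r,i)$. For large $j$, (a) holds for $V_j$, so the inequalities of (b) fail for some $W_j\in K_r$ with $W_j\sim_rV_j$. By Proposition~\ref{apriori}, applied with a larger $r$ if necessary, the $W_j$ are bounded in every $H^N$. Hence a subsequence converges in $C^\infty$ to some $W\in K_r$. Discrete eigenvalues and their multiplicities are stable under norm convergence, so $W\sim_rV$. The measure $\nu$ provided by (b) for $(V,W)$ then serves also for $(V_j,W_j)$ with large $j$. This is a contradiction, so the set is open.

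Now let $V_0\in X$ and $N\geq2$, and take $s=N+1$. Then $V_\ka\to V_0$ in $C^N$. Put $\e=\ka^{-s}$. Since $(V_0,G_{z,\ka})=O(\ka^{-\infty})$, (a) holds for $V_\ka$ if $\ka$ is large. So does (b), since a sequence of counterexamples $W_\ka$ would contradict Proposition~\ref{key}. Thus the set is dense.
\end{proof}

We need one more generic condition. For $V\in X$ and $z=(x,\theta)$ put
$$
v_z(\alpha)=u_V(x,\theta+\alpha),\qquad d_z(\alpha)=\omega^\perp(\theta+\alpha)\cdot\nabla_xu_V(x,\theta+\alpha).
$$
We call $V$ \emph{non-degenerate at $z$} if $v_z'(0)\neq0$ and the five functions
\begin{equation}\label{five}
d_z\cos^2\alpha,\quad d_z\cos\alpha\sin\alpha,\quad d_z\sin^2\alpha,\quad v_z'\cos\alpha,\quad v_z'\sin\alpha
\end{equation}
have a non-zero Wronskian at $\alpha=0$. Fix a point $z_*\in\Omega\times\R$.

\begin{lemma}
The potentials non-degenerate at $z_*$ form an open dense subset of $X$.
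\end{lemma}
\begin{proof}
The condition is the non-vanishing of a continuous polynomial on $X$, so one example suffices. We may assume $z_*=(0,0)$. In polar coordinates $(s,\alpha)$ take $V=a(s)P(\alpha)+b(s)Q(\alpha)$. Here $P,Q$ are supported near $\alpha=0$, and $a,b\in C_0^\infty(0,s_0)$, with $s_0$ small, satisfy
$$
\int a\,ds=\int s^{-1}b\,ds=1,\qquad\int b\,ds=\int s^{-1}a\,ds=0 .
$$
Then $v_{z_*}=P$ and $d_{z_*}=Q'$ near $\alpha=0$. Choose $P=e^\alpha$ and $Q=\alpha$ there. The functions \eqref{five} then form a fundamental system for the constant coefficient equation with characteristic roots $0$, $\pm2i$, $1\pm i$.
\end{proof}

Let $\mathcal Z\subset\Omega\times\R$ be countable and dense. We define $\mathcal R$ as the set of potentials that are non-degenerate at $z_*$ and lie in $\mathcal U(z,r,i)$ for all $z\in\mathcal Z$ and $r,i\in\N$. By Baire's theorem, $\mathcal R$ is a dense $G_\delta$ set.

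For the rest of this section fix $V\in\mathcal R$ and $W$ as in Theorem~\ref{main}. Choose $r$ so that $W\in K_r$ and $W\sim_rV$. Let $z\in\mathcal Z$. Letting $i\to\infty$ in (a), (b) and passing to a subsequence, we obtain $\ka_i\to\infty$, $\e_i\geq e^{-\sqrt{\ka_i}}$ and a probability measure $\nu$ on $\Sigma_r$ such that, with $f_i=\e_i^{-1}\Pi_{\ka_i}W$,
\begin{gather}
\e_i^{-1}(V,G_{z,\ka_i})\to1,\quad\norm{f_i}\to1,\quad\text{$\nu$ is the semiclassical measure of $f_i$},\label{lim1}\\
\Phi_m(W,\nu;\alpha)=\Phi_m(V,\nu_z;\alpha)\quad\text{for all }m,\alpha.\label{lim2}
\end{gather}

\textbf{3. A local similarity.}
Let $O\subset\Omega\times\R$ be a small neighbourhood of $z_*$, on which $V$ is non-degenerate and $\abs{v_z'(0)}$ is bounded away from zero.

\begin{lemma}\label{pencil}
There is $\alpha_0>0$ such that for every $z\in O$ one can find $\abs y\leq r$, $\vartheta\in[0,\pi]$ and a sign with
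$$
u_W(y,\vartheta\pm\alpha)=v_z(\alpha),\qquad\abs\alpha\leq\alpha_0 .
$$
\end{lemma}
\begin{proof}
By compactness it suffices to consider $z\in O\cap\mathcal Z$, provided that $\alpha_0$ is independent of $z$. Write $v=v_z$. To a point $(y,\zeta)\in\supp\nu$ associate the function $w(\alpha)=u_W(y,\theta(\zeta)+\alpha)$. Let $I_w(\alpha)$ be the closed interval with endpoints $w(\pm\alpha)$, and define $I_v(\alpha)$ in the same way. Denote by $\mathrm{un}(I)$ the uniform probability measure on an interval $I$; it is a point mass if $I$ is a point.

The number $S_m(a,b)/(m+1)$ is the $m$'th moment of the uniform measure on the interval between $a$ and $b$. Therefore \eqref{lim2} means that
\begin{equation}\label{mix}
\int\mathrm{un}(I_w(\alpha))\,d\nu=\mathrm{un}(I_v(\alpha)).
\end{equation}
It follows that $I_w(\alpha)\subset I_v(\alpha)$ everywhere on $\supp\nu$. Hence $w(0)=v(0)$ and $\abs{w'(0)}\leq\abs{v'(0)}$. Comparing the second moments about $v(0)$ in \eqref{mix} as $\alpha\to0$, we get $\int w'(0)^2d\nu=v'(0)^2$. Thus $\abs{w'(0)}=\abs{v'(0)}$ on $\supp\nu$.

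Choose $\alpha_0$ so that on $[-\alpha_0,\alpha_0]$ the derivatives $v'$ and $w'$ differ from their values at $0$ by at most $\abs{v'(0)}/2$. This can be done uniformly in $z$ and $w$. For $0<\alpha\leq\alpha_0$, all the intervals $I_w(\alpha)$ then contain a common neighbourhood of $v(0)$. Evaluating \eqref{mix} on this neighbourhood gives
$$
\int\abs{I_w(\alpha)}^{-1}d\nu=\abs{I_v(\alpha)}^{-1}.
$$
Together with the inclusion, this yields $I_w(\alpha)=I_v(\alpha)$ on $\supp\nu$. Since $v$ and $w$ are strictly monotone, $w(\pm\alpha)=v(\alpha)$ for $\abs\alpha\leq\alpha_0$, the sign being that of $v'(0)w'(0)$.
\end{proof}

The next proof compares two parametrizations of the same data at a regular value. A similar device is used in the theory of generic rigidity of frameworks \cite{Co}.

\begin{lemma}\label{similar}
There is a similarity $g$ of the plane, of some ratio $\varrho>0$, such that $\wt W=\varrho\,W\circ g$ satisfies $u_{\wt W}=u_V$ on a non-empty open set of lines meeting $\Omega$.
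\end{lemma}
\begin{proof}
1. Consider the smooth map $\mathcal P_V:z\mapsto v_z$ from $O$ to $C[-\alpha_0,\alpha_0]$. Define $\mathcal P$ on two copies of $\R^2\times\R$ in the same way, using $W(x_1,x_2)$ on the first copy and $W(x_1,-x_2)$ on the second. By Lemma~\ref{pencil}, $\mathcal P_V(O)\subset\mathcal P(M)$ for a compact set $M$.

The range of $d\mathcal P_V$ is spanned by $d_z\cos\alpha$, $d_z\sin\alpha$ and $v_z'$. These functions are linearly independent, because the functions \eqref{five} are. So, after shrinking $O$, there is a continuous linear map $\pi_0$ into $\R^3$ such that $\pi_0\mathcal P_V$ is a diffeomorphism of $O$ onto an open set.

By Sard's theorem, this open set contains a regular value of $\pi_0\mathcal P$. Over a small ball around that value, $M$ is covered by finitely many sheets on which $\pi_0\mathcal P$ is a diffeomorphism. We obtain finitely many diffeomorphisms $\Psi$, defined on a common open subset of $O$, such that at each point $\mathcal P\circ\Psi=\mathcal P_V$ for one of them. Finitely many closed sets cannot cover an open set unless one of them has interior. So this equality holds for one $\Psi=(y,\vartheta)$ on an open ball $O'$. Replacing $W$ by its reflection if necessary, we have
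\begin{equation}\label{sheet}
u_W(y(z),\vartheta(z)+\alpha)=u_V(x,\theta+\alpha),\qquad z=(x,\theta)\in O',\quad\abs\alpha\leq\alpha_0 .
\end{equation}

2. Differentiate \eqref{sheet} along a tangent vector $e$ at $z$. The gradient of an X-ray transform in $x$ is orthogonal to the line, and the angular derivatives of both sides equal $v_z'$. Hence
$$
\wt d(\alpha)a_e(\alpha)=d_z(\alpha)b_e(\alpha)+c_ev_z'(\alpha),
$$
where $\wt d$ does not depend on $e$, and
$$
a_e=\omega^\perp(\vartheta+\alpha)\cdot dy(e),\qquad b_e=\omega^\perp(\theta+\alpha)\cdot dx(e),\qquad c_e=d\theta(e)-d\vartheta(e).
$$
Here $a_e$ and $b_e$ are linear forms in $(\cos\alpha,\sin\alpha)$. Eliminate $\wt d$ between the equations for two vectors $e$, $e'$. The independence of the functions \eqref{five} gives
$$
a_{e'}b_e=a_eb_{e'},\qquad c_ea_{e'}=c_{e'}a_e .
$$
Choose a basis $e_1,e_2,e_3$ such that $a_{e_1},a_{e_2}$ are linearly independent and $a_{e_3}=0$. This is possible since $\Psi$ is a diffeomorphism. The second relation gives $c_e=0$ for all $e$. Since $a_{e_1}$ and $a_{e_2}$ are coprime, the first gives $b_e=\lambda a_e$ for all $e$, with a number $\lambda=\lambda(z)\neq0$.

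Thus $\vartheta-\theta$ is constant on $O'$, and $dy=\lambda^{-1}U\,dx$, where $U$ is the rotation through this constant angle. As $dy$ is closed, $d(\lambda^{-1})\wedge dx_1=d(\lambda^{-1})\wedge dx_2=0$, and so $\lambda$ is constant. Hence $y=g(x)$ for a similarity $g$ that maps $\ell(z)$ to $\ell(\Psi(z))$. It remains to put $\alpha=0$ in \eqref{sheet}.
\end{proof}

\textbf{4. End of the proof.}
The following lemma is a special case of the analytic microlocal regularity of the Radon transform \cite{BQ}.

\begin{lemma}\label{gauss}
If $f\in C_0^\infty(\R^2)$ and $u_f=0$ on all lines close to $\ell(z)$, then $(f,G_{z,\ka})=O(e^{-c\ka})$ for some $c>0$.
\end{lemma}
\begin{proof}
We may assume $z=(0,0)$. Up to a constant times a power of $\ka$, $G_{z,\ka}(x)$ is the real part of
$$
\int e^{i\xi\cdot x}e^{-\abs{\xi-\ka\omega^\perp(0)}^2/2\ka}d\xi .
$$
Write $\xi=\sigma\omega^\perp(\beta)$. With an error $O(e^{-c\ka})$, we may restrict $\beta$ to a small interval around $0$ and integrate in $\sigma$ over $\R$ with the Jacobian $\sigma$. The $\sigma$-integral is Gaussian. It depends on $x$ only through $b=x\cdot\omega^\perp(\beta)$, and it is $O(\ka^2\jap be^{-\ka b^2/2})$. Its pairing with $f$ is its integral in $b$ against $u_f(b\omega^\perp(\beta),\beta)$, which vanishes for small $\abs b$.
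\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
Take $g$, $\varrho$ and $\wt W$ from Lemma~\ref{similar}, and put $F=u_{\wt W}-u_V$. Let $L$ be the set of lines that meet $\Omega$ and have a neighbourhood on which $F=0$. It is open and non-empty.

1. Let $z=(x,\theta)\in\mathcal Z$ and $\ell(z)\in L$. Put $G_i=\varrho^{-1}G_{z,\ka_i}\circ g^{-1}$, so that $\norm{G_i}\to1$. By Lemma~\ref{gauss},
$$
(W,G_i)=(\wt W,G_{z,\ka_i})=(V,G_{z,\ka_i})+O(e^{-c\ka_i}).
$$
Moreover, $\norm{(1-\Pi_{\ka_i})G_i}=O(e^{-c\ka_i})$. Since $\e_i\geq e^{-\sqrt{\ka_i}}$, \eqref{lim1} gives $(f_i,G_i)\to1$, and therefore $\norm{f_i-G_i}\to0$.

So $\nu$ is the semiclassical measure of $G_i$. It is carried by the two points $(g(x),\pm\zeta)$, where $\zeta$ is orthogonal to $g(\ell(z))$ and $\abs\zeta=1/\varrho$. But $\nu$ lives on $\Sigma_r$. Hence $\varrho=1$, and $g$ is an isometry. Now \eqref{lim2} with $m=1$ reads
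\begin{equation}\label{odd}
F(x,\theta+\alpha)+F(x,\theta-\alpha)=0,\qquad\alpha\in\R .
\end{equation}

2. By continuity, \eqref{odd} holds whenever $x\in\Omega$ and $\ell(x,\theta)\in L$. Let $\Omega'$ be the non-empty open set of points of $\Omega$ that lie on some line of $L$. For $x\in\Omega'$ we have $F(x,\beta)=-F(x,2\theta-\beta)$ for all $\beta$ and for all $\theta$ in an interval. Differentiation in $\theta$ shows that $F(x,\cdot)$ is constant, and then it is zero. Thus every line meeting $\Omega'$ belongs to $L$. Every point of $\Omega$ lies on such a line, so $\Omega'=\Omega$.

3. We have shown that $F=0$ on all lines meeting $\Omega$, and hence on all lines where $u_V\neq0$. In polar coordinates for $y-x$,
$$
\iint\frac{V(x)V(y)}{\abs{x-y}}\,dx\,dy=\int_0^\pi\!\!\int_\R u_V(b\omega^\perp(\theta),\theta)^2\,db\,d\theta .
$$
By (K5), $u_V$ and $u_{\wt W}$ therefore have the same $L^2$ norm on the space of lines. So $u_{\wt W}$ vanishes wherever $u_V$ does, and $F\equiv0$. The X-ray transform is injective, and thus $W\circ g=V$.
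\end{proof}

\section{Proof of Proposition~\ref{apriori}}\label{s3}

\textbf{1. The terms of the Dyson series.}
Let $d\sigma$ be the uniform probability measure on the simplex $\{\sigma_a>0,\ \sigma_1+\dots+\sigma_j=1\}$. Indices $a$ are taken modulo $j$. Duhamel's formula gives
\begin{equation}\label{dyson}
\Tr(e^{-\tau(H+W)}-e^{-\tau H})=\sum_{j\geq1}\frac{(-\tau)^j}{j!}\int\Tr(We^{-\tau\sigma_1H}\cdots We^{-\tau\sigma_jH})\,d\sigma .
\end{equation}
On the subspace $\xi_1+\dots+\xi_j=0$ of $\R^{2j}$ we use the measure $d\xi=(2\pi)^{2-2j}d\xi_1\cdots d\xi_{j-1}$, and we put $\rho=\max_a\jap{\xi_a}$.

\begin{lemma}\label{gaussian}
There are absolute constants $\tau_1,C>0$ with the following property. For $j\geq2$ and $0<\tau<\tau_1$,
$$
4\pi\sinh\tau\,\Tr(We^{-\tau\sigma_1H}\cdots We^{-\tau\sigma_jH})=\int e^{-\tau q_\tau(\xi)}\prod_a\wh W(\xi_a)\,d\xi,
$$
where $q_\tau$ is a quadratic form that depends on $\sigma$, is holomorphic in $\abs\tau<\tau_1$, and satisfies
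$$
\abs{q_\tau-q_0}\leq C\abs\tau q_0,\qquad\tfrac12\min(\sigma_{a-1},\sigma_a)\abs{\xi_a}^2\leq q_0\leq j^2\rho^2\quad\text{for all }a.
$$
For $j=2$ one has $\tau q_\tau=\abs{\xi_1}^2\sinh(\tau\sigma_1)\sinh(\tau\sigma_2)/\sinh\tau$.
\end{lemma}
\begin{proof}
With $[x,y]=x_1y_2-x_2y_1$, the heat kernel is \cite{AHS}
$$
e^{-tH}(x,y)=(4\pi\sinh t)^{-1}\exp\bigl(-\tfrac14\abs{x-y}^2\coth t-\tfrac i2[x,y]\bigr).
$$
The cyclic product of the $j$ kernels at the points $x_1,\dots,x_j\in\R^2$ is thus a constant times $e^{-b_\tau/\tau}$, where
$$
b_\tau=\sum_a\tfrac14\tau\coth(\tau\sigma_a)\abs{x_a-x_{a+1}}^2+\tfrac i2\tau\sum_a[x_a,x_{a+1}].
$$
This is a quadratic form on $\R^{2j}$ modulo translations, and $b_0=\sum_a\abs{x_a-x_{a+1}}^2/4\sigma_a$ is positive definite there. By the semigroup property, the integral of the product over $x_2,\dots,x_j$ is $(4\pi\sinh\tau)^{-1}$. The Fourier transform of a Gaussian now gives the formula with $q_\tau=\frac14b_\tau^{-1}$. For $j=2$ the phase vanishes, and the stated expression follows.

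We have
$$
\Bigl|\sum_a[x_a,x_{a+1}]\Bigr|\leq\Bigl(\sum_a\abs{x_a-x_{a+1}}\Bigr)^2\leq4b_0 .
$$
So, as matrices, $b_\tau=b_0^{1/2}(1+O(\tau))b_0^{1/2}$ for complex $\tau$, uniformly in $j$ and $\sigma$. Inverting gives the bound for $q_\tau-q_0$.

Finally, $q_0(\xi)=\sup_x(\sum_a\xi_a\cdot x_a-b_0(x))$. Taking all points except $x_a$ equal to $0$ gives the lower bound. Summation by parts gives $q_0\leq\sum_a\sigma_a\abs{\xi_1+\dots+\xi_a}^2\leq j^2\rho^2$.
\end{proof}

Put $m_0(\tau,\xi)=\int_0^1e^{-\tau t(1-t)\abs\xi^2}dt$ for $\xi\in\R^2$, and
$$
m_2=\int(e^{-\tau q_\tau}-e^{-\tau q_0})\,d\sigma\quad(j=2),\qquad
m_j=(-\tau)^{j-2}\int e^{-\tau q_\tau}d\sigma\quad(j\geq3).
$$

\begin{lemma}\label{deriv}
There is $\tau_0>0$ such that $\abs{\partial_\tau^Nm_j}\leq C_Nj^{2N+1}e_{N-1}(\tau,\rho)$ for $N\geq1$, $j\geq2$ and $0<\tau\leq\tau_0$.
\end{lemma}
\begin{proof}
Consider the disc $\abs{\tau'-\tau}\leq d=cj^{-2}(\tau+\rho^{-2})$. If $c$ and $\tau_0$ are small, then $\abs{\tau'}\leq1$ and $\abs{q_{\tau'}-q_0}\leq q_0/2$ in this disc. Also $d\,q_0\leq c(\tau q_0+1)$. So for any $q$ on the segment between $q_0$ and $q_{\tau'}$,
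$$
\operatorname{Re}(\tau'q)\geq\tfrac12\tau q_0-\tfrac32d\,q_0\geq\tfrac14\tau q_0-1 .
$$
It follows that in the disc
$$
\abs{m_j(\tau')}\leq C\abs{\tau'}\int e^{-\tau q_0/8}d\sigma .
$$
For $j=2$ we have used here that $\abs{\tau'}\abs{q_{\tau'}-q_0}\leq C\abs{\tau'}^2q_0\leq C\abs{\tau'}(\tau q_0+1)$.

Each $\sigma_a$ has a density not exceeding $j$. By the lower bound on $q_0$, the last integral is at most $Cj(1+\tau\rho^2)^{-1}$. Since $\abs{\tau'}\leq2(\tau+\rho^{-2})$, we get $\abs{m_j(\tau')}\leq Cj\rho^{-2}$. Cauchy's estimate for the derivatives completes the proof.
\end{proof}

\textbf{2. Proof of Proposition~\ref{apriori}.}
By \eqref{dyson} and Lemma~\ref{gaussian},
\begin{gather*}
4\pi\tau^{-2}\sinh\tau\,\Tr(e^{-\tau(H+W)}-e^{-\tau H})=-\tau^{-1}\int W\,dx+Y_W(\tau),\\
Y_W(\tau)=\frac1{8\pi^2}\int_{\R^2}m_0\abs{\wh W}^2d\xi+\sum_{j\geq2}\frac1{j!}\int m_j\prod_a\wh W(\xi_a)\,d\xi .
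\end{gather*}
The norms $\norm{\wh W}_{L^1}$ are bounded on $K_r$. In particular, $Y_W$ is bounded as $\tau\to0$.

Let $\xi_a$ and $\xi_b$ be the two largest frequencies. Since the frequencies add up to zero, $\jap{\xi_a}$ and $\jap{\xi_b}$ are at least $\rho/j$. Hence
$$
e_{N-1}(\tau,\rho)\leq j^{2N}e_{N-1}(\tau,\jap{\xi_a})^{1/2}e_{N-1}(\tau,\jap{\xi_b})^{1/2}.
$$
By Lemma~\ref{deriv} and the Cauchy--Schwarz inequality, the $N$'th derivative of the sum over $j$ is $O(\mathcal E_{N-1}(W,\tau))$, uniformly on $K_r$. On the other hand,
$$
(-\partial_\tau)^Nm_0=\abs\xi^{2N}\int_0^1(t(1-t))^Ne^{-\tau t(1-t)\abs\xi^2}dt\asymp\abs\xi^{2N}(1+\tau\abs\xi^2)^{-N-1}.
$$
Therefore, for $W\in K_r$ and $0<\tau\leq\tau_0$,
\begin{equation}\label{twosided}
c\,\mathcal E_N(W,\tau)-C\mathcal E_{N-1}(W,\tau)\leq(-\partial_\tau)^NY_W(\tau)\leq C\mathcal E_N(W,\tau).
\end{equation}
In the upper bound we have used $e_{N-1}\leq2e_N$.

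Now let $W\sim_rV$. By (K1), $\Xi_W-\Xi_V$ is supported in a bounded interval that depends only on $r$. Its $L^1$ norm is bounded in terms of $r$ as well. Indeed, all potentials in $K_r$ lie between $-V_1$ and $V_1$ for a fixed $V_1\in C_0^\infty$, and the spectral shift function is monotone in the perturbation \cite{Ya}. By Krein's trace formula,
$$
Y_W(\tau)-Y_V(\tau)-\tau^{-1}\int(W-V)\,dx=-4\pi\frac{\sinh\tau}\tau\int(\Xi_W-\Xi_V)e^{-\tau\lambda}d\lambda .
$$
Letting $\tau\to0$ shows that $\int(W-V)\,dx=0$. So each derivative of $Y_W-Y_V$ is bounded on $(0,\tau_0]$ in terms of $r$. Now \eqref{twosided} yields
$$
\mathcal E_N(W,\tau)\leq C\bigl(1+\mathcal E_N(V,\tau)+\mathcal E_{N-1}(W,\tau)\bigr).
$$
Since $\mathcal E_0(W,\tau)\leq C$ and $\mathcal E_{N-1}(V,\tau)\leq2\mathcal E_N(V,\tau)$, induction on $N$ proves the proposition for $\tau\leq\tau_0$. For $\tau_0\leq\tau\leq1$ it is trivial. \qed

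\section{Proof of Proposition~\ref{key}}\label{s4}

\textbf{1. Estimates for the multilinear terms.}
Fix $p\geq2$ and $w\in C_0^\infty(0,\infty)$. We average the moments over $n$ with the weight $w(k_n/\ka)$. Put
$$
T_j(\psi_1,\dots,\psi_j)=\sum_nw(k_n/\ka)I_n^{(j,p)}(\psi_1,\dots,\psi_j),\qquad
\norm\psi_*^2=\int\Bigl(1+\frac\ka{\abs\xi}\Bigr)\abs{\wh\psi(\xi)}^2d\xi .
$$
If $\psi$ is supported in a fixed disc, then $\norm\psi_*^2\lesssim\ka\norm\psi^2$.

\begin{lemma}\label{multi}
Let $\psi_1,\dots,\psi_j$ be real Schwartz functions, and let $a\neq b$. Suppose that the $\psi_i$ with $i\neq a,b$ are supported in a fixed disc. Then, for large $\ka$ and with $C$ independent of $j$,
\begin{equation}\label{Tj}
\abs{T_j(\psi_1,\dots,\psi_j)}\leq(C\log\ka)^j\ka^{2-j}\norm{\psi_a}_*\norm{\psi_b}_*\prod_{i\neq a,b}\norm{\psi_i}_{L^\infty}.
\end{equation}
For $j=p$, the factor $(C\log\ka)^j$ can be replaced by a constant. Moreover, for any fixed $C_0$ and real Schwartz $\psi$,
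\begin{equation}\label{HS}
\sum_{l\leq C_0\ka^2}\norm{P_l\psi P_{l+d}}_{S_2}^2\lesssim\norm\psi_*^2\quad\text{uniformly in }d\in\Z_+ .
\end{equation}
\end{lemma}
\begin{proof}
1. Take the formula of Lemma~\ref{gaussian} with $j=2$ and $\tau=\ka^{-2}$, and continue it analytically to $\tau\sigma_1=\tau+it$, $\tau\sigma_2=-it$. The real part of $\tau q_\tau$ becomes $\abs{\xi_1}^2\coth\tau\sin^2t$. Hence
$$
\Bigl|\sum_{l,l'}e^{-\tau\Lambda_l}e^{2it(l'-l)}\norm{P_l\psi P_{l'}}_{S_2}^2\Bigr|
\lesssim\ka^2\int e^{-\ka^2\abs\xi^2\sin^2t}\abs{\wh\psi(\xi)}^2d\xi .
$$
The integral of the right-hand side over $\abs t\leq\pi/2$ is $O(\norm\psi_*^2)$. Taking the $d$'th Fourier coefficient in $t$ gives \eqref{HS}. The bound for $j=p$ follows from \eqref{HS} with $d=0$, (K2) and the Cauchy--Schwarz inequality.

2. Put $Q_n=(1+\abs{H-\Lambda_n})^{-1/2}$. On the contour of integration, $R(z)=Q_nC_n(z)Q_n$ with $\norm{C_n(z)}\leq3$. For $k_n\asymp\ka$ and $\psi$ supported in a fixed disc, (K2) gives
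$$
\norm{Q_n\psi Q_n}\lesssim\norm\psi_{L^\infty}\sum_l\jap l^{-1/2}\jap{l-n}^{-1}\lesssim\ka^{-1}\log\ka\,\norm\psi_{L^\infty}.
$$
Thus \eqref{Tj} will follow from the bound
\begin{equation}\label{QQ}
\sum_{n\leq C_0\ka^2}\norm{Q_n\psi Q_n}_{S_2}^2\lesssim(\log\ka)^2\norm\psi_*^2 .
\end{equation}
The left-hand side is at most $2\sum_{l,d\geq0}c_{l,d}\norm{P_l\psi P_{l+d}}_{S_2}^2$, where
$$
c_{l,d}=\sum_{n\leq C_0\ka^2}\jap{l-n}^{-1}\jap{l+d-n}^{-1}.
$$
Note that $\norm{P_l\psi}_{S_2}^2=\norm\psi^2/2\pi$, since $P_l(x,x)=1/2\pi$. If $l>2C_0\ka^2$, then $c_{l,d}\lesssim\ka^2l^{-2}$, and these terms contribute $O(\norm\psi^2)$. If $l\leq2C_0\ka^2$, then $c_{l,d}\lesssim\jap d^{-1}\log\ka$. Among the latter terms, those with $d>\ka^2$ contribute $O(\log\ka\,\norm\psi^2)$. Those with $d\leq\ka^2$ contribute $O((\log\ka)^2\norm\psi_*^2)$, by \eqref{HS}. This proves \eqref{QQ}.
\end{proof}

The main term will be computed by the next lemma, which is proved in section~\ref{s5}. For $W\in C_0^\infty(\R^2)$ and $0<\abs\zeta<2k$ write
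$$
u_\pm=u_W\bigl(x,\theta(\zeta)\pm\arcsin(\abs\zeta/2k)\bigr).
$$

\begin{lemma}\label{semi}
Let $W,\chi\in C_0^\infty(\R^2)$ be real and let $a,b\in\Z_+$. Let $\varphi_h$, $h\to0$, be real Schwartz functions, bounded in $L^2$, with semiclassical measure $\nu$. Suppose that $\norm{(1-\chi)\varphi_h}=O(h^\infty)$ and that $\wh\varphi_h$ is supported in $\{C^{-1}\leq h\abs\xi\leq C\}$. Put $A_n=h^{-1}P_nWP_n$ and $B_n=P_n\varphi_hP_n$. Then
$$
\sum_nw(hk_n)\Tr(A_n^aB_nA_n^bB_n)\to\frac1{2\pi^2}\int_0^\infty\frac{w(k)\,k}{(2\pi k)^{a+b}}
\int_{\abs\zeta<2k}\frac{u_+^au_-^b+u_-^au_+^b}{\abs\zeta\sqrt{4k^2-\abs\zeta^2}}\,d\nu\,dk .
$$
\end{lemma}

\textbf{2. The frequency content of $W_\ka$.}
We now adopt the hypotheses of Proposition~\ref{key} and put $\e=\ka^{-s}$, $h=1/\ka$. All $V_\ka$ and $W_\ka$ lie in $K_{r'}$ for some $r'\geq r$. Up to $O(\ka^{-\infty})$ in every Sobolev norm, $\chi_0G_{z,\ka}$ has frequencies in $\ka/2\leq\abs\xi\leq2\ka$. Hence $\mathcal E_N(V_\ka,\tau)\lesssim1+\e^2e_N(\tau,\ka)$. Proposition~\ref{apriori} with $\tau=\lambda^{-2}$ gives, for every $N$ and all $\lambda\geq1$,
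\begin{equation}\label{env}
\beta(\lambda):=\Bigl(\int_{\lambda\leq\abs\xi\leq2\lambda}\abs{\wh W_\ka}^2d\xi\Bigr)^{1/2}\lesssim\lambda^{-N}+\e\min\{\lambda/\ka,(\ka/\lambda)^N\}.
\end{equation}
Choosing $N$ large, we see that for any fixed $\delta>0$
\begin{equation}\label{env2}
\beta(\lambda)\lesssim\e\min\{\lambda/\ka,(\ka/\lambda)^2\},\qquad\lambda\geq\ka^\delta .
\end{equation}

The set $K_r$ is precompact in the uniform norm, and $f_\ka$ is bounded in $L^2$ by \eqref{env2}. So we can pass to a subsequence along which $W_\ka\to W$ uniformly and $f_\ka$ has a semiclassical measure $\nu$. By \eqref{env}, $W$ is smooth, and so $W\in K_r$.

Let $\gamma\in C_0^\infty(\R^2)$ be a real radial function, equal to $1$ for $\abs\xi\leq1$ and to $0$ for $\abs\xi\geq2$. Let $\chi\in C_0^\infty(\R^2)$ be real and equal to $1$ near $\{\abs x\leq r'\}$. For $0<\delta\leq1/8$ put $\lambda_1=\ka^\delta$, $\lambda_2=\ka^{2\delta}$, and write $W_\ka=W^{(1)}+W^{(2)}+W^{(3)}$, where
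$$
W^{(1)}=\chi\gamma(D/\lambda_1)W_\ka,\qquad W^{(3)}=\chi\bigl(1-\gamma(D/\lambda_2)\bigr)W_\ka .
$$
Outside any neighbourhood of $\{\abs x\leq r\}$, the functions $\gamma(D/\lambda_i)W_\ka$ are $O(\ka^{-\infty})$ in the Schwartz sense. In particular, the factor $\chi$ does not affect the estimates that follow. Summing \eqref{env2} over dyadic $\lambda$, we get
\begin{equation}\label{pieces}
\norm{W^{(3)}}_*\lesssim\e,\qquad\norm{W^{(2)}}_*\lesssim\e\ka^{-3/8},\qquad
\norm{W^{(2)}}_{L^\infty}+\norm{W^{(3)}}_{L^\infty}\lesssim\e\ka .
\end{equation}
Thus $W^{(1)}\to W$ uniformly. In the same way, \eqref{env} gives
\begin{equation}\label{smooth}
\norm{W^{(1)}+W^{(2)}}_{C^N}\lesssim1\qquad\text{if }2\delta(N+2)\leq s .
\end{equation}

By \eqref{env2}, $\e^{-1}W^{(3)}-f_\ka\to0$ in $L^2$. So $\nu$ is also the semiclassical measure of $\e^{-1}W^{(3)}$, whatever $\delta$ is, and it is supported in $\{\abs x\leq r\}$. Again by \eqref{env2}, no mass escapes to $\abs\zeta=\infty$, and
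\begin{equation}\label{tight}
\norm{f_\ka}^2\to\nu(\R^4),\qquad\nu\{\abs\zeta\leq t\}\lesssim t^2\quad(t>0).
\end{equation}

\textbf{3. The limit of the averaged moments.}
For $m\in\Z_+$ define
$$
F_m(k)=\int_{\abs\zeta<2k}\frac{S_m(u_+,u_-)}{\abs\zeta\sqrt{4k^2-\abs\zeta^2}}\,d\nu .
$$
By \eqref{tight},
\begin{equation}\label{Fbound}
\int_t^{2t}\abs{F_m(k)}\,dk\lesssim\int_{\abs\zeta<4t}\abs\zeta^{-1}d\nu\lesssim\min\{t,1\}.
\end{equation}

\begin{lemma}\label{limit}
Suppose that $\int w(k)k^{1-i}dk=0$ for $i=0,1,\dots,p+2s$. Then
$$
\e^{-2}\ka^{p-2}\sum_nw(k_n/\ka)M_n^{(p)}(W_\ka)\to\frac p{2\pi^2}\int_0^\infty w(k)(2\pi k)^{2-p}F_{p-2}(k)\,k\,dk .
$$
\end{lemma}
\begin{proof}
Call a quantity negligible if it is $o(\e^2\ka^{2-p})$. By (K3), the sum over $n$ equals $\sum_{j\geq p}\frac pjT_j(W_\ka,\dots,W_\ka)$. By \eqref{Tj}, the total contribution of $j>J=p+2s+1$ is negligible. For $p\leq j\leq J$, substitute $W_\ka=W^{(1)}+W^{(2)}+W^{(3)}$ and expand.

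1. \emph{Terms without $W^{(3)}$.} By Poisson summation and the assumption on $w$,
$$
\sum_nw(k_n/\ka)k_n^{-i}=O(\ka^{-\infty}),\qquad i=0,\dots,p+2s .
$$
The expansion (K4) can be rewritten in powers of $k_n^{-1}$. Hence $\ka^{p+2s-1}T_j(\psi,\dots,\psi)$ is bounded as $\ka\to\infty$, for each real smooth $\psi$ supported in $\supp\chi$. These expressions are continuous homogeneous polynomials on a Fr\'echet space. By the uniform boundedness principle and polarization, there is $N$ such that
$$
\abs{T_j(\psi,\dots,\psi)}\lesssim\ka^{1-p-2s}\norm\psi_{C^N}^j,\qquad p\leq j\leq J .
$$
The number $N$ does not depend on $\delta$. We now fix $\delta$ so that \eqref{smooth} holds with this $N$. The terms without $W^{(3)}$ add up to $T_j(\psi,\dots,\psi)$ with $\psi=W^{(1)}+W^{(2)}$, which is negligible.

2. \emph{Terms with one $W^{(3)}$ and no $W^{(2)}$.} By cyclicity we may put $W^{(3)}$ in the first place. For functions supported in a disc $\mathbb D$ that contains $\supp\chi$ in its interior, \eqref{Tj} gives
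$$
\abs{T_j(\psi,\psi_2,\dots,\psi_j)}\lesssim\ka^2\norm\psi\prod_{i\geq2}\norm{\psi_i}_{L^\infty}.
$$
So $T_j(\psi,W^{(1)},\dots,W^{(1)})=\int\psi\,\mathcal D\,dx$ for some $\mathcal D\in L^2(\mathbb D)$.

Magnetic translations commute with $H$. Therefore $T_j$ is invariant under a simultaneous translation of all its arguments, and a derivative of $\psi$ can be transferred to the other arguments. Since $\norm{\partial^\mu W^{(1)}}_{L^\infty}\lesssim\lambda_1^{\abs\mu}$, we obtain $\norm{\mathcal D}_{H^m(\mathbb D)}\lesssim\ka^2\lambda_1^m$ for every $m$. Consequently,
$$
T_j(W^{(3)},W^{(1)},\dots,W^{(1)})=\int\chi\mathcal D\,\bigl(1-\gamma(D/\lambda_2)\bigr)W_\ka\,dx=O\bigl(\ka^2(\lambda_1/\lambda_2)^m\bigr).
$$
This is negligible, as $m$ is arbitrary.

3. \emph{Other small terms.} By \eqref{Tj} and \eqref{pieces}, the following terms are negligible: those containing both $W^{(2)}$ and $W^{(3)}$; those containing $W^{(3)}$ at least three times; and those with $j>p$ containing $W^{(3)}$ twice.

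4. \emph{The main terms.} There remain the terms of $T_p$ with two arguments $W^{(3)}$ and $p-2$ arguments $W^{(1)}$. Here \eqref{Tj} holds without logarithms, so we can replace $W^{(1)}$ by $W$ with a negligible error.

Let $\psi_L\in C_0^\infty(\R^2\setminus\{0\})$ be radial, with $0\leq\psi_L\leq1$ and $\psi_L(\zeta)=1$ for $L^{-1}\leq\abs\zeta\leq L$. Put $\varphi_h=\e^{-1}\psi_L(hD)W^{(3)}$. By \eqref{env2},
$$
\limsup_{\ka\to\infty}\norm{\e^{-1}W^{(3)}-\varphi_h}_*\lesssim L^{-1/2}.
$$
So, up to an error $O(L^{-1/2})+o(1)$, the main terms multiplied by $\e^{-2}\ka^{p-2}$ equal
$$
\frac p2\sum_{a+b=p-2}\ \sum_nw(hk_n)\Tr(A_n^aB_nA_n^bB_n).
$$
Lemma~\ref{semi} applies to $\varphi_h$, with a slightly larger cut-off $\chi$ and with the measure $\psi_L^2\nu$. Finally we let $L\to\infty$, using dominated convergence as in \eqref{Fbound}.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{key}}]
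Lemma~\ref{limit} also applies to the sequence $V_\ka$ itself. In that case $W$ and $\nu$ are replaced by $V_0$ and $\nu_z$; denote the corresponding functions by $F_m^0$.

The moments of $V_\ka$ and $W_\ka$ coincide for large $n$. So $k^{2-p}(F_{p-2}-F_{p-2}^0)$ integrates to zero against $w(k)k\,dk$ for every $w$ satisfying the finitely many conditions of Lemma~\ref{limit}. It is therefore a linear combination of the powers $k^{-i}$, $0\leq i\leq p+2s$. Thus $F_m-F_m^0$ agrees almost everywhere with a Laurent polynomial. By \eqref{Fbound}, its mean absolute value over $[t,2t]$ stays bounded as $t\to0$ and tends to zero as $t\to\infty$. Hence
\begin{equation}\label{FF}
F_m=F_m^0\quad\text{almost everywhere, for all }m\in\Z_+ .
\end{equation}

Let $\nu_0$ be the image of $\abs\zeta^{-1}\nu$ under the map $(x,\zeta)\mapsto\abs\zeta^2$. For $m=0$, \eqref{FF} says that $\nu_0*t_+^{-1/2}=\delta_1*t_+^{-1/2}$. Convolving once more with $t_+^{-1/2}$ shows that $\nu_0$ and the point mass $\delta_1$ have the same distribution function. Since $\nu$ has no mass at $\zeta=0$, it is a probability measure on $\Sigma_r$. By \eqref{tight}, $\norm{f_\ka}\to1$.

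For $k=1/(2\sin\alpha)$, \eqref{FF} now becomes $\Phi_m(W,\nu;\alpha)=\Phi_m(V_0,\nu_z;\alpha)$ for almost all $\alpha\in(0,\pi/2)$. Both sides are continuous, even and $\pi$-periodic in $\alpha$, so the identity holds for all $\alpha$.
\end{proof}

\section{Asymptotics of traces containing two oscillating factors}\label{s5}

In this section we prove Lemma~\ref{semi}. Symbols are functions of $(x,\eta)\in\R^4$, and $\mathcal S$ denotes the Schwartz space on $\R^4$.

\textbf{1. Averaging.}
Let $J$ be the rotation through $\pi/2$. Since $H=D^2+\abs x^2/4-(x_1D_2-x_2D_1)$, the Heisenberg equations give
\begin{equation}\label{flow}
e^{itH}xe^{-itH}=e^{-tJ}(x\cos t+2D\sin t).
\end{equation}
As in \cite{We}, consider the averaged perturbation
$$
W^{\rm av}=\frac1\pi\int_{-\pi/2}^{\pi/2}e^{itH}We^{-itH}dt=\sum_nP_nWP_n .
$$
For $\eta\neq0$ put
$$
U(x,\eta)=\frac1\pi\int_\R W(x+2\sigma\eta)\,d\sigma=\frac{u_W(x,\arg\eta)}{2\pi\abs\eta}.
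$$

\begin{lemma}\label{aver}
For $g\in C_0^\infty(\R^2\times(\R^2\setminus\{0\}))$ one has $h^{-1}W^{\rm av}\Op_h(g)=\Op_h(Ug+r_h)$, where $r_h=O(h^{3/4})$ in $\mathcal S$.
\end{lemma}
\begin{proof}
Put $W^t(x)=W(e^{-tJ}x)$. By \eqref{flow}, $e^{itH}We^{-itH}$ is a superposition of the operators $e^{iy\cdot(x\cos t+2D\sin t)}$, whose action on Weyl symbols is explicit. We find that $e^{itH}We^{-itH}\Op_h(g)$ has the symbol
$$
c_t(x,\eta)=\frac1{(2\pi)^2}\int\wh{W^t}(y)\,e^{iy\cdot v}\,g\bigl(x+y\sin t,\ \eta-\tfrac h2y\cos t\bigr)\,dy,\qquad v=x\cos t+\frac{2\sin t}h\,\eta .
$$
If $(x',\eta')$ is the argument of $g$, then also $v=x'\cos t+2h^{-1}\eta'\sin t$. So, unless the integrand vanishes identically, $\abs v\geq c\abs t/h-C$ for $\abs t\leq\pi/2$. Also $\abs x+\abs\eta\lesssim\jap y$ on the support of the integrand. Put $\sigma=t/h$. Integration by parts in $y$ shows that $c_t=O(\jap\sigma^{-\infty})$ in $\mathcal S$, uniformly in $h$. The same is true of $W(x+2\sigma\eta)g$.

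On the other hand, replace $W^t$ by $W$, $v$ by $x+2\sigma\eta$, and the argument of $g$ by $(x,\eta)$. By Taylor's formula,
$$
c_t-W(x+2\sigma\eta)g=O(h\jap\sigma^C)
$$
in each seminorm of $\mathcal S$, where $C$ depends on the seminorm. Use this estimate for $\abs\sigma\leq h^{-1/(4C+4)}$ and the previous one elsewhere, and integrate in $\sigma$.
\end{proof}

\textbf{2. Reduction to a single trace.}
The components of $h(D-A)$ have the commutator $ih^2$, so $h^2H$ is a harmonic oscillator in these variables. By the semiclassical functional calculus \cite{DS}, for $\psi\in C_0^\infty(0,\infty)$ the operator $\psi(h\sqrt H)$ has the symbol $\psi_h(\eta-hA(x))$, where $\psi_h=\psi(\abs\cdot)+O(h^2)$ in the Schwartz space on $\R^2$. Hence
\begin{equation}\label{func}
\psi(h\sqrt H)\Op_h(g)=\Op_h\bigl(\psi(\abs\eta)g+r_h\bigr),\qquad r_h=O(h)\text{ in }\mathcal S,
\end{equation}
both for $g\in\mathcal S$ and for $g=\chi(x)$.

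Choose a real $\psi$ equal to $1$ on $\supp w$, and let $hk_n\in\supp w$. By (K2) and magnetic translations, $\norm{P_n\mathbf 1}\lesssim h^{1/2}$ uniformly over the indicators of all unit squares. Summing over the squares gives $\norm{P_n\jap x^{-3}}\lesssim h^{1/2}$. So $\norm{P_n\Op_h(r)}$ is bounded by $h^{1/2}$ times a seminorm of $r\in\mathcal S$.

Define the self-adjoint operators
$$
Z_a=\Op_h\bigl(U^a\chi(x)\psi(\abs\eta)\bigr).
$$
By \eqref{func}, $P_n\chi=P_nZ_0+O(h^{3/2})$. We also have $A_nP_n=h^{-1}P_nW^{\rm av}$ and $\norm{A_n}\lesssim1$. Lemma~\ref{aver} and induction on $a$ give
\begin{equation}\label{repl}
\norm{A_n^aP_n\chi-P_nZ_a}\lesssim h^{5/4}.
\end{equation}

Write $\varphi=\varphi_h$. We have $\norm{\varphi\chi P_n}_{S_2}\lesssim1$. Also $\norm{P_nZ_a\varphi}_{S_2}\lesssim1$, because $P_n(x,x)=1/2\pi$ and $\sup_y\int\abs{Z_a(x,y)}dx\lesssim1$. Replace $\varphi$ by $\chi\varphi\chi$ in $B_n$, which costs $O(h^\infty)$. Then use \eqref{repl} on the left and its adjoint on the right. This gives
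$$
\norm{A_n^aB_nA_n^b-P_nZ_a\varphi Z_bP_n}_{S_2}\lesssim h^{5/4}.
$$
There are $O(h^{-2})$ relevant values of $n$, and the sum of $\norm{B_n}_{S_2}^2$ over them is $O(1)$ by \eqref{HS}. Therefore
\begin{equation}\label{single}
\sum_nw(hk_n)\Tr(A_n^aB_nA_n^bB_n)=\frac1\pi\int_{-\pi/2}^{\pi/2}\Theta(t)\,dt+O(h^{1/4}),
\end{equation}
where
$$
\Theta(t)=\Tr\bigl(w(h\sqrt H)Z_a\,\varphi\,Z_b\,e^{itH}\varphi e^{-itH}\bigr).
$$

\textbf{3. Computation of the trace.}
Put $g_1=w(\abs\eta)U^a\chi$ and $g_2=\psi(\abs\eta)U^b\chi$. By \eqref{func} and the composition formula, for $\zeta=h\xi$ in a bounded set,
$$
w(h\sqrt H)Z_a\,e^{i\xi\cdot x}Z_b=\Op_h(g^\zeta)e^{i\xi\cdot x},\qquad g^\zeta=g_1(x,\eta)g_2(x,\eta-\zeta)+O(h)\text{ in }\mathcal S .
$$
Expand the two factors $\varphi$ in Fourier integrals and use \eqref{flow}. With $\xi''=e^{tJ}\xi'$, we obtain
\begin{gather*}
\Theta(t)=(2\pi h)^{-2}(2\pi)^{-4}\iint\wh\varphi(\xi)\overline{\wh\varphi(\xi')}\,\mathcal K_t(\xi,\xi')\,d\xi\,d\xi',\\
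\mathcal K_t(\xi,\xi')=e^{i\xi\cdot\xi''\sin t}\iint g^{h\xi}(x,\eta)\,e^{i(\xi-\xi''\cos t)\cdot x}\,e^{-2ih^{-1}\xi''\cdot\eta\sin t}\,dx\,d\eta .
\end{gather*}

Put $t=h^2\tau$. Since $h\abs{\xi'}\asymp1$, for every $N$
$$
\abs{\mathcal K_t(\xi,\xi')}\lesssim\jap{\xi-\xi''\cos t}^{-N}\jap\tau^{-N}.
$$
As $\norm{\wh\varphi}_{L^1}\lesssim h^{-1}$, the range $\abs t>h$ contributes $O(h^\infty)$ to \eqref{single}. For $\abs t\leq h$ we have $\xi''\cos t=\xi'+O(1)$, and the Schur test gives $h^2\abs{\Theta(h^2\tau)}\lesssim\jap\tau^{-2}$.

For fixed $\tau$ we have $\xi''\cos t=\xi'+O(h)$. Hence
$$
\mathcal K_t(\xi,\xi')=\int b_\tau(x,h\xi)e^{i(\xi-\xi')\cdot x}dx+O\bigl(h\jap{\xi-\xi'}^{-3}\bigr),
$$
where
$$
b_\tau(x,\zeta)=\int g_1(x,\eta)g_2(x,\eta-\zeta)e^{i\tau(\abs\zeta^2-2\zeta\cdot\eta)}d\eta .
$$
The symbol $b_\tau$ belongs to $C_0^\infty(\R^4)$, and so
$$
(2\pi h)^2\Theta(h^2\tau)=(\Op_h(b_\tau)\varphi,\varphi)+O(h)\to\int b_\tau\,d\nu .
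$$
By dominated convergence, the right-hand side of \eqref{single} tends to $(4\pi^3)^{-1}\iint b_\tau\,d\tau\,d\nu$.

Fourier inversion in $\tau$ restricts $\eta$ to the line $\abs\eta=\abs{\eta-\zeta}$. Writing $\omega=\omega(\theta(\zeta))$, we find that the limit equals
$$
\frac1{4\pi^2}\int\frac1{\abs\zeta}\int_\R g_1\bigl(x,y\omega+\tfrac12\zeta\bigr)\,g_2\bigl(x,y\omega-\tfrac12\zeta\bigr)\,dy\,d\nu .
$$
Here $\chi=1$ almost everywhere with respect to $\nu$. The vectors $y\omega\pm\zeta/2$ have the length $k=(y^2+\abs\zeta^2/4)^{1/2}$. They span the two lines with the directions $\theta(\zeta)\pm\arcsin(\abs\zeta/2k)$, and the change $y\mapsto-y$ interchanges these lines. Passing to the variable $k$, with $\abs{dy}=2k(4k^2-\abs\zeta^2)^{-1/2}dk$, we arrive at the formula of Lemma~\ref{semi}. \qed

\end{document}
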